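\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}

\begin{document}

\title[Kodaira vanishing and general projections]{Kodaira vanishing and general projections in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $0$ a smooth surface $X\subset\PP^N$ satisfies $H^1(\OO_X(-t))=0$ for all $t\ge1$, and the fibres of its general projection to $\PP^3$ have at most three points. We show that both statements fail in every positive characteristic, for the same smooth surfaces in $\PP^5$. We find the sharp bound on $t$, in terms of degree and sectional genus, from which the vanishing does hold, and we extend the counterexamples to every dimension.
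\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Let $X\subset\PP^N$ be a smooth variety of dimension $n$ over an algebraically closed field $k$. This paper is about two basic properties of the embedding: the vanishing of $H^1(\OO_X(-t))$, and the smallness of the fibres of a general projection. If $\operatorname{char}k=0$, the following holds:

\begin{thm}[\cite{Kod}, \cite{Mat}, \cite{Ran}]\label{T:0}
\
\begin{enumerate}
\item If $n\ge2$, then $H^1(\OO_X(-t))=0$ for all $t\ge1$.
\item Every fibre of a general projection $X\to\PP^{n+c}$, $c\ge1$, has at most $n/c+1$ points.
\item The $(n+2)$-secant lines of $X$ sweep out a variety of dimension at most $n+1$.
\end{enumerate}
\end{thm}

In characteristic $p>0$, Kodaira vanishing is false for \emph{ample} line bundles on smooth surfaces by \cite{Ray}; see also \cite{Muk} and \cite{Zhe}. It is false for \emph{very ample} line bundles on the homogeneous spaces of \cite{LR}, which have dimension at least $6$ and for which the non-vanishing group is $H^{n-1}(\OO_X(-1))$. To our knowledge it has remained undecided whether it holds for very ample line bundles on smooth surfaces, that is, whether (1) survives.

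As for (2) and (3), they hold in any characteristic for smooth curves, by a theorem of Samuel \cite[IV.3.8--3.10]{Har}. In higher dimension, general projections are known to be well behaved after a suitable re-embedding \cite{Rob}. For the given embedding, the results of \cite{Mat} and \cite{Ran} and their refinements in \cite{BE} and \cite{GP} need characteristic $0$.

We prove that all three statements fail in every positive characteristic, already for surfaces.

\begin{thm}\label{T:1}
Let $\operatorname{char}k=p>0$ and $n\ge2$.
\begin{enumerate}
\item For every $e\ge2$ there is a smooth variety $X\subset\PP^{2n+1}$ of dimension $n$ such that $H^1(\OO_X(-t))\ne0$ for $1\le t<p^{e-1}$.
\item Let $X\subset\PP^N$ be any smooth variety of dimension $n$, degree $d$ and sectional genus $g$, and let $t\ge1$. Then $H^1(\OO_X(-t))=0$ if $N<2n$, or if
\[pt\ge\frac{2g-2}{d}+1.\]
\end{enumerate}
\end{thm}

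\begin{thm}\label{T:2}
Let $\operatorname{char}k=p>0$, let $q$ be a power of $p$ and let $n,c\ge1$.
\begin{enumerate}
\item If $n\ge c(c+1)$, there is a smooth variety $X$ of dimension $n$ such that the lines meeting $X$ in exactly $q+1$ reduced points sweep out a variety of dimension at least $n+c+1$. The general projection $X\to\PP^{n+c}$ has a fibre containing $q+1$ distinct collinear points.
\item If $n>c$, there is a smooth variety of dimension $n$ whose general projection to $\PP^{n+c}$ has a fibre containing a collinear scheme of length $q$.
\item If $n\le c$, the fibres of the general projection of any smooth variety of dimension $n$ to $\PP^{n+c}$ have length at most $2$.
\end{enumerate}
\end{thm}

Taking $c=1$ in the first part, we see that Mather's bound and Ran's lemma fail for every $n\ge2$. The last two parts are elementary. They show that the length and the regularity of the fibres are bounded in terms of $n$ and $c$ if and only if $n\le c$. In particular the bound $n/c+1$ for the regularity, conjectured in \cite{BE} in characteristic $0$, does not extend to characteristic $p$.

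A word on terminology. Varieties are irreducible and projective. The sectional genus is the genus of a general linear curve section. A general projection to $\PP^{n+c}$ has as its centre a general linear space of codimension $n+c+1$. For a vector bundle $\mathscr E$, $\PP(\mathscr E)$ parametrizes quotients of rank one.

We outline the proofs, which are completed in Section 4. Let $\mathscr S$ and $\mathscr Q$ be the tautological bundles on a Grassmannian. We pull back $\mathscr S^\vee$ by a power of Frobenius, twist by $\OO(1)$ and take the zero locus $X$ of a general section. Zero loci of twisted Frobenius pull-backs of the null-correlation bundle are used in \cite[Section 5]{Bon} to obtain curves for which Laudal's Lemma fails, and we use the same device. The twist makes $X$ smooth. On a line, our bundle has one summand of degree $q+1$ and all the others of degree $1$, so it takes few conditions for a line to be $(q+1)$-secant. If $\mathscr Q$ has rank $2$, its Frobenius pull-back acquires on $X$ a destabilizing section which does not descend, and this produces a class in $H^1(\OO_X(-t))$. The link between such bundles and failures of vanishing goes back to \cite{Tan} and \cite{Ray}.

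For surfaces the numerical bound in Theorem \ref{T:1} is sharp, as Example \ref{E} shows. We leave two cases open: whether the vanishing holds for $N=2n$, and whether the number of distinct points in a fibre is bounded for $c<n<c(c+1)$.

\section{The Frobenius morphism}

From now on $\operatorname{char}k=p>0$. We begin by fixing some notation.

\begin{defin}
Let $F$ be the absolute Frobenius of a variety and let $q=p^e$. For a vector bundle $\mathscr E$ with a section $\sigma$ we put $\mathscr E^{(q)}=(F^e)^{\star}\mathscr E$ and $\sigma^{(q)}=(F^e)^{\star}\sigma$. In a local frame, the components of $\sigma^{(q)}$ are the $q$-th powers of those of $\sigma$. We use the same notation for vector spaces.
\end{defin}

In the rest of this section $X\subset\PP^N$ is a smooth variety of dimension $n\ge2$, degree $d$ and sectional genus $g$. The following argument is due to Tango \cite{Tan} and Mumford \cite{Mum}.

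\begin{lemma}\label{L:1}
Let $t\ge1$. If $H^0(\Omega_X(-pt))=0$, then $H^1(\OO_X(-t))=0$.
\end{lemma}
\begin{proof}
The cokernel of $\OO_X\to F_{\star}\OO_X$ embeds in $F_{\star}\Omega_X$ by the differential. So the kernel of the Frobenius map $H^1(\OO_X(-u))\to H^1(\OO_X(-pu))$ is a subquotient of $H^0(\Omega_X(-pu))$, which is zero for all $u\ge t$. Hence $H^1(\OO_X(-t))$ embeds in $H^1(\OO_X(-p^it))$ for every $i$. The latter group vanishes for $i\gg0$ by \cite[III.7.8]{Har}.
\end{proof}

To apply the lemma we use the bundle $\mathscr P$ of principal parts of $\OO_X(1)$:
\[0\to\Omega_X(1)\to\mathscr P\to\OO_X(1)\to0.\]
It is generated by $H^0(\OO_{\PP^N}(1))$, and the fibre of $\PP(\mathscr P)\subset X\times\PP^N$ over $x$ is the embedded tangent space $\mathbb T_xX$. The first part of the next lemma is the argument of \cite{Sch}.

\begin{lemma}\label{L:2}
We have $H^0(\Omega_X(-j))=0$ in each of the following cases:
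\begin{enumerate}
\item $N<2n$ and $j\ge0$;
\item $d>1$ and $j\ge(2g-2)/d+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A section of $\Omega_X(-j)\subset\mathscr P(-j-1)$ is a section of $\OO(-j-1,1)$ on $\PP(\mathscr P)$. Since $\dim\PP(\mathscr P)=2n>N$, every point of $\PP(\mathscr P)$ lies on a curve contracted by the projection to $\PP^N$. The line bundle has negative degree on these curves, so the section is zero.

(2) Suppose that there is a nonzero section, and let $C=X\cap\Lambda$ be a general linear curve section. We obtain a line subbundle $\mathscr L\subset\Omega_X(1)|_C$ of degree at least $(j+1)d$. By adjunction $\deg\mathscr P|_C=2g-2+2d$, so $\mathscr R=\mathscr P|_C/\mathscr L$ satisfies
\[\deg\mathscr R\le2g-2+d-jd\le0.\]
Being globally generated, $\mathscr R$ is trivial. Thus $\PP(\mathscr R)=C\times\Pi$ for a linear space $\Pi$ contained in $\mathbb T_xX$ for all $x\in C$. The map $\mathscr P|_C\to\OO_C(1)$ factors through $\mathscr R$, so $C\subset\Pi$. It follows that $C\subset\mathbb T_xX\cap\Lambda=\mathbb T_xC$. Hence $C$ is a line, against $d>1$.
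\end{proof}

\section{Zero loci in Grassmannians in characteristic $p$}

Let $r,m\ge2$, let $V=k^{r+m}$ and let $G$ be the Grassmannian of $r$-dimensional subspaces of $V$, in its Pl\"ucker embedding. It has dimension $rm$ and carries the tautological sequence
\[0\to\mathscr S\to V\otimes\OO_G\to\mathscr Q\to0,\qquad\det\mathscr Q=\OO_G(1).\]
Fix $q=p^e$ and put $\mathscr E=(\mathscr S^\vee)^{(q)}(1)$. Then we have the exact sequence of vector bundles
\begin{equation}\label{S:1}
0\to(\mathscr Q^\vee)^{(q)}(1)\to(V^\vee)^{(q)}\otimes\OO_G(1)\to\mathscr E\to0.
\end{equation}
An element $\lambda$ of $U=(V^\vee)^{(q)}\otimes H^0(\OO_G(1))$ is a sequence $(\lambda_1,\dots,\lambda_{r+m})$ of linear forms in the Pl\"ucker coordinates. It induces a section $s_\lambda$ of $\mathscr E$, whose zero scheme we call $X_\lambda$. As a set,
\[X_\lambda=\Big\{[S]\in G\ \Big|\ \sum_i\lambda_i([S])\,v_i^{\,q}=0\ \text{ for all }v\in S\Big\}.\]

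\begin{prop}\label{P:1}
For general $\lambda$, $X_\lambda$ is a smooth variety of dimension $r(m-1)$, with canonical bundle $\OO_{X_\lambda}(q-m)$.
\end{prop}
\begin{proof}
Write $X=X_\lambda$. It is not empty, because $r+m\le rm$ and so the $\lambda_i$ have a common zero on $G$.

Since $\OO_G(1)$ is very ample, \eqref{S:1} shows that $U\to\mathscr E/\mathfrak m_y^2\mathscr E$ is surjective for every $y\in G$. So the $\lambda$ for which $s_\lambda$ vanishes at $y$ with a differential of rank less than $r$ have codimension $r+(rm-r+1)>\dim G$. Hence $X$ is smooth of codimension $r$. The canonical bundle is given by adjunction, as $\omega_G=\OO_G(-r-m)$ and $\det\mathscr E=\OO_G(q+r)$.

For connectedness we use Sommese's argument \cite{Som} in \'etale cohomology, with coefficients $\mathbb Z/\ell$, $\ell\ne p$. By \eqref{S:1} $\mathscr E$ is ample. So the complement $W\subset\PP(\mathscr E)$ of the divisor defined by $s_\lambda$ is affine, of dimension $rm+r-1$. Moreover $W$ is an $\mathbb A^{r-1}$-bundle over $G\setminus X$. By \cite[VI.7.2]{Mil},
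\[H^i(G\setminus X)=H^i(W)=0\quad\text{for }i\ge rm+r,\]
and in particular for $i=2rm-1$. Poincar\'e duality gives $H^1_c(G\setminus X)=0$. Thus $H^0(G)\to H^0(X)$ is surjective and $X$ is connected.
\end{proof}

The next lemma will prevent $\lambda$ from descending under Frobenius.

\begin{lemma}\label{L:3}
Let $m=2$ and let $\lambda$ be general. Then some ratio $\lambda_i/\lambda_j$ is not a $p$-th power in the function field of $X_\lambda$.
\end{lemma}
\begin{proof}
Let $B\subset G$ be defined by $\lambda_1=\dots=\lambda_{r+2}=0$. By Bertini's theorem $B$ is smooth and non-empty, of dimension $r-2$. It is contained in the smooth variety $X_\lambda$, of dimension $r$, and the $\lambda_i$ generate its ideal there. So at a point $y\in B$ two of them, $\lambda_i$ and $\lambda_j$, give part of a regular system of parameters of $\OO_{X_\lambda,y}$. Then $\lambda_i/\lambda_j$ has a simple zero along a divisor and is not a $p$-th power.
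\end{proof}

We now come to the main result of this section.

\begin{prop}\label{P:2}
Let $m\ge r$ and let $\lambda$ be general. Then through a general point of $G$ there passes a line which meets $X_\lambda$ in a reduced scheme of length $q+1$.
\end{prop}
\begin{proof}
Let $S_0\subset V$ be a subspace of dimension $r-1$. The points $[S]\in G$ with $S\supset S_0$ form a linear space $\Pi\cong\PP^m$. On $\Pi$ we have $0\to S_0\otimes\OO_\Pi\to\mathscr S|_\Pi\to\OO_\Pi(-1)\to0$, and therefore
\begin{equation}\label{S:2}
0\to\OO_\Pi(q+1)\to\mathscr E|_\Pi\to(S_0^\vee)^{(q)}\otimes\OO_\Pi(1)\to0.
\end{equation}
The image of $s_\lambda$ in the last term consists of $r-1$ linear forms on $\Pi$. We call a line $L\subset\Pi$ \emph{special} for $\lambda$ if these forms vanish on it. In that case $X_\lambda\cap L$ is the zero scheme of a section of $\OO_L(q+1)$.

A flag $S_0\subset S\subset S_1$ of dimensions $r-1$, $r$, $r+1$ defines a line $L\subset\Pi$ together with a point $[S]\in L$. Let $I$ be the set of quadruples $(\lambda,S_0,S,S_1)$ such that $L$ is special for $\lambda$. The map $U\to(S_0^\vee)^{(q)}\otimes H^0(\OO_L(1))$ is surjective for every flag. So $I$ is a vector bundle over the flag variety, and it is irreducible.

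We claim that the projection $I\to U\times G$, which keeps $\lambda$ and $[S]$, is surjective. Given $\lambda$ and $S$, the map $v\mapsto\sum\lambda_i([S])v_i^{\,q}$ is the $q$-th power of a linear form on $S$. So it vanishes on a hyperplane $S_0\subset S$. For this $S_0$ the $r-1$ linear forms on $\Pi\cong\PP^m$ vanish at $[S]$. Since $m\ge r$, they vanish on a line through $[S]$, which proves the claim.

Let $I^\circ\subset I$ be the open subset where the section of $\OO_L(q+1)$ has $q+1$ distinct zeros. To see that it is not empty, take $S_0=\langle e_3,\dots,e_{r+1}\rangle$ and let $L$ be parametrized by $[a:b]\mapsto S_0+\langle ae_1+be_2\rangle$. Choose $\lambda$ with $\lambda_1|_L=b$, $\lambda_2|_L=-a$ and $\lambda_i=0$ for $i>2$. Then $L$ is special and the section is $a^qb-ab^q$, whose zeros are the points of $\PP^1(\mathbb F_q)$.

Thus $I^\circ$ is dense in $I$, and its image contains a dense open subset of $U\times G$.
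\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:1}]
Part (2) is clear if $d=1$, and otherwise it follows from Lemmas \ref{L:1} and \ref{L:2}.

For part (1) we take $r=n$, $m=2$, $q=p^e$ and $q'=p^{e-1}$. Let $X=X_\lambda$ with $\lambda$ general. By Proposition \ref{P:1} it is a smooth variety of dimension $n$. From now on all bundles are restricted to $X$, and $\mathscr Q$ has rank $2$. Since $s_\lambda$ vanishes on $X$, sequence \eqref{S:1} shows that
\[\lambda\in H^0\big(X,(\mathscr Q^\vee)^{(q)}(1)\big),\]
and this section is nonzero by Lemma \ref{L:3}. We proceed in three steps.

\begin{step}
$H^0\big(X,(\mathscr Q^\vee)^{(q')}(1)\big)=0$.
\end{step}
\noindent\emph{Proof of Step 1.}
Let $\mu$ be a nonzero section. Through the inclusion $\mathscr Q^\vee\subset V^\vee\otimes\OO_X$ we write it as a sequence $(\mu_i)$ of sections of $\OO_X(1)$. Then $\mu^{(p)}=(\mu_i^{\,p})$ is a section of $(\mathscr Q^\vee)^{(q)}(p)$, and
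\[\mu^{(p)}\wedge\lambda\in H^0\big(\OO_X(p+1-q)\big).\]
This group is zero, because $q\ge p^2>p+1$. So $\mu^{(p)}$ and $\lambda$ are proportional at the generic point of $X$. Hence $\lambda_i/\lambda_j=(\mu_i/\mu_j)^p$ whenever $\lambda_j\ne0$ on $X$, which contradicts Lemma \ref{L:3}.\hfill$\Box$

\begin{step}
$H^1\big(\OO_X(1-q')\big)\ne0$.
\end{step}
\noindent\emph{Proof of Step 2.}
Let $v\in V$ be general and let $\bar v$ be the section of $\mathscr Q$ which it induces. Since $V$ generates $\mathscr Q$, $\bar v$ vanishes only in codimension at least $2$. For $u\in\{q,q'\}$ let $\mathscr J_u$ be the image of $\bar v^{(u)}\colon(\mathscr Q^\vee)^{(u)}\to\OO_X$. If $\bar v=(a,b)$ in a local frame, then $\mathscr J_u=(a^u,b^u)$. In particular $\mathscr J_q\subset\mathscr J_{q'}$.

Applying $\bar v^{(q)}$ to $\lambda$, we get the linear form
\[h=\sum_iv_i^{\,q}\lambda_i\in H^0\big(\mathscr J_q(1)\big)\subset H^0\big(\mathscr J_{q'}(1)\big).\]
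It is nonzero on $X$, as $v$ is general. The Koszul complex of $\bar v^{(q')}$ gives the exact sequence
\[0\to\OO_X(1-q')\to(\mathscr Q^\vee)^{(q')}(1)\to\mathscr J_{q'}(1)\to0.\]
By Step 1 the connecting map $H^0(\mathscr J_{q'}(1))\to H^1(\OO_X(1-q'))$ is injective. So the image of $h$ is a nonzero class.\hfill$\Box$

\begin{step}
$H^1(\OO_X(-t))\ne0$ for $1\le t<q'$.
\end{step}
\noindent\emph{Proof of Step 3.}
A general hyperplane section $Y$ of $X$ is a variety of positive dimension, so $H^0(\OO_Y(-t))=0$ for $t\ge1$. Hence $H^1(\OO_X(-t-1))$ embeds in $H^1(\OO_X(-t))$ for $t\ge1$, and we conclude by Step 2.\hfill$\Box$

\medskip
Finally, a general projection embeds $X$ in $\PP^{2n+1}$ without changing $\OO_X(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
We start with an observation. Let $Y\subset\PP^N$ be a variety of dimension at least $n+c+1$, and suppose that each point of a dense open subset $Y^\circ$ lies on a line meeting $X$. A general linear space $\Lambda$ of codimension $n+c+1$ misses $X$ and meets $Y^\circ$, so it meets one of these lines $L$. Since $L\not\subset\Lambda$, the projection from $\Lambda$ contracts $L$. Therefore $X\cap L$ is contained in a fibre.

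(1) Take $r=m=c+1$ and $\lambda$ general. Then $X_\lambda$ is smooth of dimension $c(c+1)$, and it has codimension $c+1$ in $G$. Put $j=n-c(c+1)$ and consider
\[X=X_\lambda\times\PP^j\subset Y=G\times\PP^j\]
in the Segre embedding. By Proposition \ref{P:2}, a general point of $Y$ lies on a line $L\times\{z\}$ meeting $X$ in exactly $q+1$ reduced points. Since $\dim Y=n+c+1$, the observation applies.

(2) We use the graph of Frobenius, a familiar non-reflexive variety. Let $\varphi\colon\PP^n\to\PP^n$ raise the coordinates to the $q$-th power, and let
\[X=\{(\varphi(x),x)\}\subset Y=\PP^n\times\PP^n\]
in the Segre embedding. The linear space $\{\varphi(x)\}\times\PP^n$ meets $X$ in the scheme defined by the $q$-th powers of affine coordinates centred at $x$. So every line through $(\varphi(x),x)$ in this linear space meets $X$ in length $q$. These lines cover $Y$, and $\dim Y=2n\ge n+c+1$.

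(3) Let $\Lambda$ be the centre, of codimension $n+c+1>2n$. It misses the union of the tangent spaces of $X$, so the fibres are reduced.

If three non-collinear points lie in a fibre, their plane meets $\Lambda$ in a line. This imposes $2(n+c)\ge4n$ conditions on $\Lambda$, while the triples depend on $3n$ parameters. So it does not happen.

It remains to see that the lines meeting $X$ in at least three distinct points sweep out a set of dimension at most $2n$, since $\Lambda$ then misses them. This is clear if $X$ spans a linear space of dimension at most $n+1$. Otherwise a general curve section of $X$ is smooth and not planar, and its general secant meets it in only two points by \cite[IV.3.8--3.10]{Har}. The same then holds for the general secant of $X$. So the lines in question depend on at most $2n-1$ parameters.
\end{proof}

\section{Example}

For $r=m=2$ the two constructions coincide. In this section we describe the resulting surfaces and show that they attain the bound of Theorem \ref{T:1}.

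\begin{ex}\label{E}
Let $G\subset\PP^5$ be the quadric of lines in $\PP^3$, let $q=p^e$ with $e\ge1$, and let $\lambda_1,\dots,\lambda_4$ be general linear forms on $\PP^5$. The surface $X_q=X_\lambda$ parametrizes the lines $\ell\subset\PP^3$ on which the form $\sum\lambda_i([\ell])x_i^{\,q}$ vanishes identically. By Proposition \ref{P:1} it is smooth and irreducible, with $\omega_{X_q}=\OO_{X_q}(q-2)$.

Let $H$ be the hyperplane class and $\sigma=c_2(\mathscr S^\vee)$. Then $c_2(\mathscr E)=q^2\sigma+(q+1)H^2$. Since $\sigma H^2=1$ and $H^4=2$, we find
\[d=(q+1)^2+1,\qquad 2g-2=(q-1)d.\]
So the numerical condition of Theorem \ref{T:1}(2) reads $t\ge q/p$. Together with Step 3, this gives, for $t\ge1$,
\[H^1(\OO_{X_q}(-t))=0\iff pt\ge\frac{2g-2}{d}+1.\]
Thus the bound is sharp in every characteristic, for arbitrarily large thresholds.

If $C$ is a smooth section of $X_q$ by a hypersurface of degree $t$, the kernel of the restriction $H^1(\OO_{X_q})\to H^1(\OO_C)$ is $H^1(\OO_{X_q}(-t))$. So this restriction is not injective for $1\le t<q/p$.

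By Proposition \ref{P:2} the $(q+1)$-secant lines of $X_q$ sweep out the fourfold $G$. Hence the general projection of $X_q$ to $\PP^3$ has a fibre containing $q+1$ distinct collinear points. Two small cases are worth recording:
\begin{enumerate}
\item For $p=q=3$ we get a surface of degree $17$ which satisfies Kodaira vanishing for all $\OO(t)$, $t\ge1$, but whose general projection has a fibre with at least four points.
\item For $p=2$ and $q=4$ we get a surface of degree $26$ and sectional genus $40$ with $H^1(\OO(-1))\ne0$, whose general projection has a fibre with at least five points.
\end{enumerate}
\end{ex}

\begin{remark}
Lazarsfeld's proof \cite{Laz} of the sharp regularity bound for smooth complex surfaces uses both Kodaira vanishing for $\OO_X(1)$ and the fact that the fibres of a general projection to $\PP^3$ have length at most $3$. For $e\ge2$ the surface $X_q$ has neither property. We do not claim that the regularity bound itself fails in characteristic $p$.
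\end{remark}

\begin{thebibliography}{Mum}

\bibitem[BE]{BE} R. Beheshti and D. Eisenbud, \emph{Fibers of generic projections}, Compos. Math. \textbf{146} (2010), 435--456.

\bibitem[Bon]{Bon} P. Bonacini, \emph{Laudal's Lemma in positive characteristic}, J. Algebraic Geom. \textbf{18} (2009), 459--475.

\bibitem[GP]{GP} L. Gruson and C. Peskine, \emph{On the smooth locus of aligned Hilbert schemes, the $k$-secant lemma and the general projection theorem}, Duke Math. J. \textbf{162} (2013), 553--578.

\bibitem[Har]{Har} R. Hartshorne, \emph{Algebraic Geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem[Kod]{Kod} K. Kodaira, \emph{On a differential-geometric method in the theory of analytic stacks}, Proc. Nat. Acad. Sci. U.S.A. \textbf{39} (1953), 1268--1273.

\bibitem[LR]{LR} N. Lauritzen and A. P. Rao, \emph{Elementary counterexamples to Kodaira vanishing in prime characteristic}, Proc. Indian Acad. Sci. Math. Sci. \textbf{107} (1997), 21--25.

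\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{A sharp Castelnuovo bound for smooth surfaces}, Duke Math. J. \textbf{55} (1987), 423--429.

\bibitem[Mat]{Mat} J. N. Mather, \emph{Generic projections}, Ann. of Math. (2) \textbf{98} (1973), 226--245.

\bibitem[Mil]{Mil} J. S. Milne, \emph{\'Etale Cohomology}, Princeton University Press, 1980.

\bibitem[Muk]{Muk} S. Mukai, \emph{Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics}, Kyoto J. Math. \textbf{53} (2013), 515--532.

\bibitem[Mum]{Mum} D. Mumford, \emph{Pathologies III}, Amer. J. Math. \textbf{89} (1967), 94--104.

\bibitem[Ran]{Ran} Z. Ran, \emph{The (dimension$+2$)-secant lemma}, Invent. Math. \textbf{106} (1991), 65--71.

\bibitem[Ray]{Ray} M. Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C. P. Ramanujam---a tribute, Springer, 1978, 273--278.

\bibitem[Rob]{Rob} J. Roberts, \emph{Generic projections of algebraic varieties}, Amer. J. Math. \textbf{93} (1971), 191--214.

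\bibitem[Sch]{Sch} M. Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. \textbf{1} (1992), 175--181.

\bibitem[Som]{Som} A. J. Sommese, \emph{Submanifolds of abelian varieties}, Math. Ann. \textbf{233} (1978), 229--256.

\bibitem[Tan]{Tan} H. Tango, \emph{On the behavior of extensions of vector bundles under the Frobenius map}, Nagoya Math. J. \textbf{48} (1972), 73--89.

\bibitem[Zhe]{Zhe} X. Zheng, \emph{Counterexamples of Kodaira vanishing for smooth surfaces in positive characteristic}, J. Pure Appl. Algebra \textbf{221} (2017), 2431--2444.

\end{thebibliography}

\end{document}
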